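# Characteristics, Bianchi identities and the h-principle for PDEs of principal type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Gromov's h-principle on open manifolds from differential inequalities to nonlinear systems of differential equations with non-singular real characteristics. The systems may be elliptic, hyperbolic or ultrahyperbolic, and may have split Bianchi identities. Without any invariance assumption, every formal solution is uniformly approximated by a genuine one outside a closed totally disconnected set. As an application, a metric of any signature on an open manifold of dimension at least four is homotopic to an Einstein metric.

*MSC: 58A20, 35N10, 53C25, 53C42. Keywords: formal integrability, characteristics, principal type, holonomic approximation, h-principle.*

## Introduction

Spencer cohomology, characteristics and non-characteristic restrictions ([S], [G], [KL]) describe the power series solutions of a system of differential equations. We show that for a wide class of nonlinear systems these formal data also govern the smooth solutions in the large.

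Let $\pi$ be a fibre bundle over a manifold $M$ of dimension $n\ge2$. Let $\mathcal E=\{F=0\}\subset J^k\pi$ be a formally integrable system of class $C^\infty$, with prolongations $\mathcal E_l\subset J^l\pi$ (§1). Here $F$ takes values in a vector bundle $E$, and $\ell$ denotes its linearization. Fix an open set $\mathcal R\subset\mathcal E_l$, with preimage $\mathcal R_\infty\subset\mathcal E_\infty$. A *formal solution* is a smooth section of $\mathcal R_\infty\to M$. It is *holonomic* if it has the form $j^\infty u$.

**Definition 1.** The system is of *principal type on* $\mathcal R$ if there is a total differential operator $B:E\to E'$ on $\mathcal R_\infty$ with $B\ell=0$ (the Bianchi identity) and the following properties.

**(P1)** The principal symbols satisfy
$$\sigma_\xi(\ell)\,\mathbf a(\xi)+\mathbf b(\xi)\,\sigma_\xi(B)=p(\xi)\cdot1_E ,$$
where $\mathbf a,\mathbf b,p$ are homogeneous polynomials in $\xi\in T^*M$ depending smoothly on the point of $\mathcal R$. The polynomial $p$ is real and scalar, and $d_\xi p\ne0$ for all real $\xi\neq0$.

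**(P2)** The map $\sigma_\xi(B)$ is onto for all complex $\xi\ne0$, and $BR=1$ for some total differential operator $R$.

For determined and underdetermined systems one takes $E'=0$, and (P2) is void. This covers scalar equations of any order with non-singular real characteristic cone, in particular all non-degenerate second order equations. It also covers determined and underdetermined elliptic systems. The Einstein equation in any signature satisfies (P1), and for $n\ge4$ it satisfies (P2) at generic jets.

Call a closed set $\Xi\subset M$ *tame* if each of its compact subsets can be covered by the interiors of finitely many disjoint smooth closed balls of arbitrarily small diameter. A tame set is totally disconnected. Fix a metric inducing the projective limit topology on $\mathcal E_\infty$.

**Theorem 1.** *Let $\mathcal E$ be of principal type on $\mathcal R$, let $\tau$ be a formal solution, and let $\varepsilon$ be a positive continuous function on $M$. There are a tame set $\Xi$ and a continuous section $\tilde\tau$ of $\mathcal R_\infty$ such that $\operatorname{dist}(\tilde\tau,\tau)<\varepsilon$ and $\tilde\tau=j^\infty u$ on $M\setminus\Xi$, where $u$ is a smooth solution of $\mathcal E$.*

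*The same holds for families $\tau_z$ depending continuously on a point $z$ of a compact metric space, with $\Xi$ independent of $z$, and with $\tilde\tau_z=\tau_z$ whenever $\tau_z$ is holonomic.*

A manifold is *open* if it has no compact components.

**Theorem 2.** *Let $M$ be open and $\pi$ a natural bundle. Let $\mathcal E$ be of principal type on $\mathcal R$, and let $\mathcal E$ and $\mathcal R$ be invariant under local diffeomorphisms of $M$. Then $u\mapsto j^lu$ is a weak homotopy equivalence from the space of smooth solutions with jets in $\mathcal R$ to the space of continuous sections of $\mathcal R$.*

**Corollary.** *Let $M$ be an open $n$-manifold.*

1. *If $n\ge4$ and $\lambda\in\mathbb R$, every pseudo-Riemannian metric on $M$ is homotopic to one with $\operatorname{Ric}(g)=\lambda g$. In particular, $M$ has a Ricci-flat metric of signature $(n-i,i)$ iff $TM$ has a subbundle of rank $i$.*
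2. *Let $N$ be a pseudo-Riemannian manifold with $\dim N>n$. Consider the immersions $M\to N$ with non-degenerate induced metric. The inclusion of those with zero mean curvature is a weak homotopy equivalence.*
3. *Let $n=2$, let $N$ be a Riemannian 3-manifold, and let $M,N$ be orientable. The inclusion of the immersions of extrinsic curvature $-1$ into those of negative extrinsic curvature is a weak homotopy equivalence. Every regular homotopy class contains an immersion of extrinsic curvature $-1$.*

No completeness is asserted here.

For open relations, Theorem 2 is due to Gromov [Gr], and the approximation near polyhedra that underlies it is due to Eliashberg and Mishachev [EM]; see [MT], [PT] for later versions. Their methods extend to microflexible equations, such as those with a differentially invertible linearization. Determined equations are usually not of this kind: microflexibility of the Laplace or wave equation would give non-zero solutions with compact support. Convex integration [Sp] treats underdetermined systems, and Lohkamp's h-principles [Lo] treat curvature inequalities.

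The closest h-principles for rigid equations that we know come from complex analysis, for instance [F] on holomorphic submersions and [FL] on minimal surfaces in $\mathbb R^N$. For real principal type, local solvability of nonlinear equations is treated in [GY], following [BGY], and semi-global solvability of linear ones in [DH].

We first construct very accurate approximate solutions which jump across small non-characteristic plates. This adapts the interpolation of [EM], combined with a fragmentation in the manner of Thurston. A Nash–Moser iteration [M], with new plates at each step, then solves the equation to infinite order on a compact set. The plates intercept all bicharacteristics, so a second iteration gives a true solution near this set. Examples in §8 show the role of the hypotheses.

## 1. Formal solutions

We take $F$ to be a section of a vector bundle $E$ over an open subset of $J^k\pi$. *Formal integrability* (cf. [Go]) means the following. The equations $D^\alpha F=0$, $|\alpha|\le l-k$, define a submanifold $\mathcal E_l$ whose conormal bundle is spanned by their differentials. The map $\mathcal E_k\to M$ is a submersion, and the maps $\mathcal E_{l+1}\to\mathcal E_l$ are affine bundles.

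This is automatic if at each point $\sigma_\xi(\ell)$ is onto for some $\xi$. Indeed, the transposed symbol is then injective on polynomials, so all prolonged symbols are onto.

The coefficients of a total differential operator $P$ are smooth functions of jets of a fixed finite order. Evaluating them on a section $u$ gives a linear operator $P_u$.

We may assume that the unknown is a map $u:M\to\mathbb R^\nu$. To see this, embed the total space of $\pi$ in $M\times\mathbb R^\nu$ over $M$, and pull $\mathcal E$ back by a fibrewise tubular retraction. Locally this only adds unknowns that do not enter the equations. The hypotheses persist, and solutions project to solutions.

Now $J^\infty$ is a vector bundle. Choose a retraction over $M$ of a neighbourhood of $\mathcal E_k$ onto $\mathcal E_k$, and lift it successively through the affine bundles $\mathcal E_{l+1}\to\mathcal E_l$. This gives a smooth retraction $\varrho$ of a neighbourhood of $\mathcal E_\infty$ onto $\mathcal E_\infty$. Two close formal solutions are therefore joined by
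$$\varrho\big((1-t)\tau+t\tau'\big),\qquad 0\le t\le1. \tag{1}$$

Spaces of smooth sections carry the weak $C^\infty$ topology. Let $Z$ be the parameter space in Theorem 1, and $Z_0$ the closed set of $z$ for which $\tau_z$ is holonomic. All sections constructed below depend continuously on $z$, while subsets of $M$ and constants do not depend on it. We usually omit $z$.

Fix a complete Riemannian metric on $M$. Write $K(\delta)$ for the closed $\delta$-neighbourhood of a set $K$, and $K(-\delta)$ for the set of points whose closed $\delta$-ball lies in $K$. The $C^t$ norm is $\|\cdot\|_t$.

## 2. Characteristics

We first reduce the linearized system to a determined one with scalar symbol. Let $d=\deg p$.

**Proposition 1.** *There are a trivial bundle $V$ and total differential operators $Y:E\to V$, $\Theta:V\to E$, $Q:V\to\mathbb R^\nu$, $\Delta:V\to V$ on $\mathcal R_\infty$ such that*
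$$\Theta Y\ell=\ell,\qquad \ell Q=\Theta\Delta,$$
*and $\Delta$ has order $d$ and principal symbol $p\cdot1_V$.*

**Proof.** Put $T=T_xM$ and $b=\operatorname{ord}B$. By (P2) and the Nullstellensatz, the map
$$\sigma(B):S^jT\otimes E\to S^{j+b}T\otimes E'$$
is onto for $j\ge j_0$. One $j_0$ serves all points, because the matrices for which surjectivity fails form a descending chain of algebraic sets.

Let $\mathfrak k_j$ be the kernel of this map. For $j\ge j_0+2$, the quotient $\mathfrak k_j/T\mathfrak k_{j-1}$ is the second Koszul homology of $\operatorname{Coker}\sigma(B)$ in degree $j+b$, dual to a Spencer group $H^{*,2}$ of the symbol of $B^*$. It vanishes, since the cokernel is zero in degree $j+b-2$.

Let $\operatorname{Diff}_j(E)$ be the space of total operators of order $\le j$ from the trivial line bundle to $E$. With functions acting on the right, it is the module of sections of a vector bundle, and composition with $B$ is linear. The map
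$$B:\operatorname{Diff}_j(E)\to\operatorname{Diff}_{j+b}(E')$$
is onto for $j\ge j_1=j_0+b+\operatorname{ord}R$: remove the terms of order $\ge j_0+b$ using the symbol, and apply $R$ to the rest. So its kernel $\mathfrak K_j$ is finitely generated. For $j>j_1$, every section of $\mathfrak k_j$ is the symbol of an element of $\mathfrak K_j$, since any lift can be corrected by an operator of order $j-1$.

Fix $t>j_1+1$, and let $\Theta:V\to E$ have generators of $\mathfrak K_t$ as its columns. Since $\mathfrak k_{t+j}=S^jT\cdot\mathfrak k_t$, induction on $j$ gives
$$\mathfrak K_{t+j}=\Theta\circ\operatorname{Diff}_j(V).$$
The same factorization holds for operators defined on any vector bundle, since such a bundle is a summand of a trivial one.

We have $B(1-RB)=0$, so $1-RB=\Theta Y$ for some $Y$. Hence $\Theta Y\ell=\ell$.

Choose a scalar operator $\hat p$ with symbol $p$ and an operator $\hat{\mathbf a}$ with symbol $\mathbf a$. Put $Q=\hat{\mathbf a}\Theta$. The operator $\Theta\hat p-\ell Q$ is annihilated by $B$. It has order $\le t+d-1$, by (P1) and $\sigma(B)\sigma(\Theta)=0$. Thus it equals $\Theta X$ with $\operatorname{ord}X\le d-1$, and we set $\Delta=\hat p-X$. $\square$

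Increase $l$ so that all coefficients depend on $l$-jets, and embed $E$ in a trivial bundle. Extend the coefficients, by a retraction over $M$, to an open set $\mathcal U\subset J^l$ with $\mathcal U\cap\mathcal E_l=\mathcal R$. All jets considered below lie over $\mathcal U$.

**Lemma 2.** *There is an integer $r$ such that for every $t$, pointwise,*
$$|j^tF(u-Q_u\phi)|\le C\Big(\big|j^{t+r}\big(\Delta_u\phi-Y_uF(u)\big)\big|+|j^{t+r}F(u)|^2+|j^{t+r}\phi|^2\Big),$$
*provided $j^{t+r}u$ lies in a given compact set and $|j^{t+r}\phi|$ is small.*

**Proof.** Up to a remainder quadratic in $j^k(Q_u\phi)$, the section $F(u-Q_u\phi)$ equals
$$\Theta_u\big(Y_uF(u)-\Delta_u\phi\big)+(1-\Theta Y)_uF(u)+(\Theta\Delta-\ell Q)_u\phi .$$
By formal integrability, a function on $J^i$ vanishing on $\mathcal E_i$ is $O(|j^{i-k}F|)$ on compact sets. It is $O(|j^{i-k}F|^2)$ if its vertical differential also vanishes there.

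The first bound applies to the coefficients of $\Theta\Delta-\ell Q$. The second applies to $(1-\Theta Y)F$, whose linearization on $\mathcal R_\infty$ is $(1-\Theta Y)\ell=0$. They apply equally to the total derivatives of these functions. $\square$

We take $r$ larger than $n$, $l$ and the orders of all the operators above.

Next we restrict to non-characteristic hyperplanes. Let $x=(x_1,x')$ be coordinates with $p(j^lu,dx_1)\ne0$. Given $g$, $c$ and $N$, there is a unique polynomial
$$G_{c,N}\,g=\sum_{j=d}^{d+N-1}\phi_j(x')(x_1-c)^j\quad\text{with}\quad \Delta_uG_{c,N}\,g-g=O\big((x_1-c)^N\big). \tag{2}$$
It is found recursively. Each $\phi_j(x')$ is linear in the $N$-jet of $g$ at $(c,x')$. The coefficients of this linear expression are polynomials in $1/p(j^lu,dx_1)$ and in the $N$-jets of the coefficients of $\Delta_u$ at that point. In particular, the construction is local in $x'$.

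**Lemma 3.** *For all $t,L$ there are $t'\ge t$ and an operation $\mathcal M_c$ with the following properties. The $t$-jet of $\mathcal M_c(u)$ at $(x_1,x')$ is a smooth function of $c$ and of the $(t'+k)$-jets of $u$ at $(x_1,x')$ and $(c,x')$. On a segment $I=\{|x_1-c|\le2h\}\times\{x'\}$,*
$$|j^t\mathcal M_c(u)|\le Ce,\qquad \big|j^tF\big(u+\mathcal M_c(u)\big)\big|\le C(e^L+h^L),\qquad e=\max_I|j^{t'}F(u)|.$$
*Here $e,h$ are small, and $j^{t'+k}u(I)$ lies in a given compact set on which $dx_1$ is non-characteristic.*

**Proof.** First take $-Q_uG_{c,N}Y_uF(u)$ with $N=t+r+L$. Taylor's formula on $I$ and Lemma 2 give the claim with $e^2$ in place of $e^L$. Now perform $i$ such corrections in succession, where $2^i\ge L$, choosing their orders from the last to the first. $\square$

## 3. Screens

**Definition 2.** The *width* $\operatorname{wd}H$ of a set $H\subset M$ is the infimum of the $\epsilon$ for which $H$ is covered by the interiors of finitely many disjoint smooth closed balls of diameter $<\epsilon$.

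**Lemma 4.** *If $H,H'$ are compact and $\operatorname{wd}H'<\delta$, then $\operatorname{wd}(H\cup H')\le\operatorname{wd}H(\delta)+2\delta$.*

**Proof.** Cover $H(\delta)$ by balls $B_i$, and $H'$ by balls $B'_j$ of diameter $<\delta$. Inside each $B_j'$ choose a ball $b_j$ missing all $\partial B_i$. Some diffeomorphism $\psi$ supported in $\bigcup\operatorname{int}B'_j$ takes each $H'\cap B_j'$ into $\operatorname{int}b_j$.

It moves points by less than $\delta$. So $\psi(H\cup H')$ is covered by the $B_i$ together with those $b_j$ that lie outside them. Apply $\psi^{-1}$ to these balls. $\square$

**Lemma 5.** *A closed polyhedron of positive codimension can be moved off a tame set $\Xi$ by an arbitrarily $C^0$-small diffeotopy.*

**Proof.** The set $\Xi$ is locally compact and totally disconnected. Hence it is a locally finite union of disjoint compact sets, and it is covered by the interiors of a locally finite family of disjoint small balls. Within each ball, compress $\Xi$ into a smaller ball missing the polyhedron. Take the inverse diffeotopy. $\square$

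Fix a periodic partition of unity $\rho_1+\dots+\rho_m=1$ on $\mathbb R^{n-1}$ in which each $\operatorname{supp}\rho_\mu$ is a union of disjoint closed cubes. Products of functions of one variable give one with $m=2^{n-1}$. For $0<\beta\le\alpha$, define the *screen*
$$\Sigma[\alpha,\beta]=\bigcup_{\mu=1}^m\ \beta\big(\mathbb Z+\tfrac\mu m\big)\times\alpha\operatorname{supp}\rho_\mu\ \subset\ \mathbb R\times\mathbb R^{n-1}.$$
Its components are called *plates*. We use two properties, in a fixed compact part of a chart.

**(S1)** The $\gamma$-neighbourhood of a union of plates has width $\le C\alpha$ if $\gamma\le\beta/C$. Indeed, the plates are convex, have diameter $O(\alpha)$, and are separated by distances at least proportional to $\beta$.

**(S2)** A regular arc on which $dx_1\ne0$ at a point $x$ meets a plate within distance $O(\beta)$ of $x$, once $\alpha$ and $\beta/\alpha$ are small. Indeed, some $\rho_\mu(x'/\alpha)$ is at least $1/m$, and it stays positive until the arc reaches a level in $\beta(\mathbb Z+\mu/m)$.

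## 4. Iteration

The following scheme will be used twice. Fix a compact set $\mathcal K\subset J^r$ lying over $\mathcal U$, and an integer $L\ge20r$. Constants may depend on $\mathcal K$ and $L$, but not on $u,K,\delta$.

Call $(u,K,\delta)$ an *$L$-approximation* if $K$ is compact, $u$ is smooth near $K$, $j^ru(K)\subset\mathcal K$, and on $K$
$$|F(u)|\le\delta^L,\qquad |j^{r+t}u|\le\delta^{-t}\quad(1\le t\le L^3). \tag{3}$$
Then $|j^tF(u)|\le C\delta^{-t}$ for $t\le L^3$. Interpolation on balls of radius $\delta$ gives
$$|j^tF(u)|\le C\delta^{L-1-t}\quad\text{on }K(-\delta),\quad t\le L^2. \tag{4}$$
Take a cut-off $\chi$ supported in $K(-\delta)$ and equal to 1 on $K(-2\delta)$, with $\|\chi\|_t\le C_t\delta^{-t}$. Put $g=\chi Y_uF(u)$, so that
$$\|g\|_t\le C\delta^{L-1-r-t},\qquad t\le L^2-r. \tag{5}$$
A *corrector* consists of a compact set $K^+\subset K(-3\delta)$ and a smooth $\phi$ supported in $K$, such that
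$$\|\phi\|_t\le C\delta^{L-2r-5t/4}\quad(t\le10L),\qquad |j^r(\Delta_u\phi-g)|\le C\delta^{2L}\ \text{ on }K^+. \tag{6}$$
Given a corrector, set
$$\delta^+=\delta^{3/2},\qquad v=-Q_u\phi,\qquad u^+=u+Sv .$$
Here $S$ is smoothing at scale $\delta^+$, built in charts from a compactly supported kernel with vanishing moments of orders $1,\dots,8L$. It enlarges supports by $O(\delta^+)$ and satisfies
$$\|Sv\|_t\le C_t(\delta^+)^{-t}\|v\|_0,\qquad \|Sv-v\|_r\le C(\delta^+)^{8L}\|v\|_{r+8L}.$$

**Lemma 6.** *Let $(u_0,K_0,\delta_0)$ be an $L$-approximation, with $j^ru_0(K_0)$ in a fixed compact subset of $\operatorname{int}\mathcal K$. Suppose correctors are available at each step, for this and all larger values of $L$. If $\delta_0$ is small, there is a sequence of steps $(u_j,K_j,\delta_j)$ such that $\|u_j-u_0\|_{[L/2]}\le2\delta_0$ and $u_j-u_0$ converges in $C^\infty(M)$. For $u=\lim u_j$, the section $F(u)$ vanishes to infinite order on $\bigcap K_j$.*

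**Proof.** In one step, $\|v\|_t\le C\delta^{L-4r-5t/4}$ for $t\le9L$. Hence $\|Sv-v\|_r\le C\delta^{2L}$. For small $\delta$, Lemma 2, (4) and (6) give
$$|F(u^+)|\le C\delta^{2L-8r}\le(\delta^+)^{L+1}\quad\text{on }K^+ .$$
Also $\|Sv\|_t\le C_t\delta^{L-4r-3t/2}$ for all $t$. Thus
$$\|Sv\|_{[L/2]}\le\delta,\qquad (\delta^+)^t|j^{r+t}u^+|\le\delta^{t/2}\cdot\delta^t|j^{r+t}u|+C_t\delta . \tag{7}$$
The first inequality keeps the jets in $\mathcal K$. The second preserves the derivative bounds in (3), on any set where they hold initially. So the step can be repeated indefinitely.

If it is repeated with $L$ fixed, (7) gives $\delta_j^t\sup_{K_j}|j^{r+t}u_j|\to0$ for every $t\ge1$. After finitely many steps we therefore have an $(L+1)$-approximation with $\delta_j$ as small as we wish. Continue with $L+1$, then $L+2$, and so on. Convergence follows from (7), and vanishing to infinite order from (4). $\square$

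## 5. Proof of Theorem 1

Let $u^0$ be the 0-jet of $\tau$. Let $W$ be compact, possibly empty, and let $\eta>0$ be such that $\tau$ is holonomic near $W(3\eta)$. Fix a compact set $A\supset W(3\eta)$.

At each point there is a basis of non-characteristic covectors. So we can choose finitely many charts $O_i$, with coordinates defined near $\overline O_i$, and functions $\chi_i(x,z)\ge0$ with the following properties. Each $\chi_i$ is compactly supported in $O_i\times Z$, and $\sum\chi_i=1$ on $A(1)\times Z$. On $\operatorname{supp}\chi_i$, all coordinate differentials of $O_i$ are non-characteristic for $\tau$.

List all the coordinates as $f_1,\dots,f_q$, extended smoothly to $M$. If $f_a$ belongs to $O_i$, put $\theta_a=\chi_i/n$, and fix a compact neighbourhood $P_a\subset O_i$ of the projection of $\operatorname{supp}\theta_a$. Let $\Sigma_a[\alpha,\beta]$ be the screen in this chart with $x_1=f_a$, keeping only the plates that meet $P_a$ and miss $W(\eta)$.

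We regard $\tau$ as a family of approximate solutions with $q$ parameters, and eliminate these one at a time. Jets are always taken in $x$.

**Lemma 7.** *Let $0\le a\le q$, let $s$ be large, and put $\epsilon=1/s$. There are arbitrarily small $\delta>0$, a compact set $H$, and a family $U(x,y)$, $y=(y_{a+1},\dots,y_q)$, defined and smooth in $x$ for*
$$\operatorname{dist}(x,A)<1-\epsilon,\qquad x\notin H,\qquad |y_b-f_b(x)|<\delta\quad(b>a),$$
*such that:*

1. *$\operatorname{wd}H(\delta)<\epsilon$, and $H$ misses $W(\eta-\epsilon)$;*
2. *$j^sU$ is $\epsilon$-close to the $s$-jet part of $\tau$, and $|j^sF(U)|\le\delta^s$;*
3. *$j^sU$ is Lipschitz in $y$ with constant $\delta^{-1}$;*
4. *$U=u^0$ on $W(3\eta-\epsilon)$ and for $z\in Z_0$, and $U$ is independent of $y_b$ outside the $\epsilon$-neighbourhood of $\operatorname{supp}\theta_b$ in $M\times Z$.*

**Proof.** Let $a=0$. Borel's construction, applied to $\tau-j^\infty u^0$, gives a smooth map $\hat U(x,\bar x)$ near the diagonal with $j^\infty_{\bar x}\hat U(\cdot,\bar x)=\tau(\bar x)$. It equals $u^0(x)$ whenever $\tau(\bar x)=j^\infty_{\bar x}u^0$. All derivatives of $F(\hat U)$ vanish to infinite order on the diagonal.

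For $y$ close to $f(x)$ and each $O_i\ni x$, let $\bar x_i$ be the point whose coordinates in that chart are the corresponding entries of $y$. Average the $\bar x_i$ with weights proportional to $\chi_i(\bar x_i,z)$, using an embedding of $M$ in a Euclidean space and a tubular projection. The result $\bar x(x,y)$ is locally independent of $x$, and $\bar x(x,f(x))=x$. The family $U=\hat U(x,\bar x(x,y))$, with $H=\emptyset$, works for all small $\delta$.

Now pass from $a-1$ to $a$. Apply Lemma 3 with $t=s+k$ and $L=4s+2$, and put
$$s'=t'+k,\qquad N=6s'+6,\qquad s''=NL+2s'.$$
Take $\delta,H,U$ from the induction hypothesis for $s''$, and let $h=\delta^N$. Work in the chart with $x_1=f_a$, on the $2/s''$-neighbourhood of $\operatorname{supp}\theta_a$ and outside $H(\delta/4)$. There $dx_1$ is uniformly non-characteristic.

For $c\in h\mathbb Z$, let $U_c$ be $U$ with $y_a=c$. For $0\le\mu\le m$ and $|x_1-c|\le2h$, put
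$$\lambda_\mu=(\rho_1+\dots+\rho_\mu)(x'/\delta^2),\qquad w_\mu=(1-\lambda_\mu)U_c+\lambda_\mu U_{c+h},$$
$$u_\mu=w_\mu+\mathcal M_c(w_\mu)-(1-\lambda_\mu)\mathcal M_c(U_c)-\lambda_\mu\mathcal M_c(U_{c+h}).$$
By item 3,
$$|j^{s'}(w_\mu-U_c)|\le Ch\delta^{-1-2s'}\le h^{2/3}.$$
Hence $|j^{t'}F(w_\mu)|\le h^{1/2}$. The last two terms of $u_\mu$ have $t$-jets of size $O(\delta^{s''-2s'})=O(h^L)$. Lemma 3 now gives
$$|j^s(u_\mu-U_c)|\le Ch^{1/2},\qquad |j^sF(u_\mu)|\le Ch^{2s+1}. \tag{8}$$
The Lipschitz constant of $j^su_\mu$ in the remaining parameters is at most $C\delta^{-1-2s'}\le h^{-2}$.

We have $u_0=U_c$ and $u_m=U_{c+h}$. Since $\mathcal M_c$ is local in $x'$, we also have $u_\mu=u_{\mu-1}$ when $x'\notin\delta^2\operatorname{supp}\rho_\mu$. Define the new family to be $u_{\mu-1}$ on the layer
$$c+(\mu-1)h/m<x_1<c+\mu h/m,\qquad 1\le\mu\le m.$$
The layers fit together smoothly except on the plates of the screen with $\alpha=\delta^2$, $\beta=h$.

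Wherever $U$ is independent of $y_a$ near both $(x_1,x')$ and $(c,x')$, the formula returns $U$. So the new family extends by $U$ away from $\operatorname{supp}\theta_a$, and it has no jumps on the discarded plates.

Take $h^2$ as the new $\delta$, and $H(\delta/4)\cup\Sigma_a[\delta^2,h]$ as the new $H$. Item 1 follows from (S1) and Lemma 4, and item 2 from (8). Item 3 was checked above. Item 4 persists because the construction at $x$ uses only points within distance $O(h)$ of $x$. $\square$

**Proposition 8.** *For every $s$ there are a compact set $K$, with $W\subset K\subset A$, and a smooth $u$ near $K$, such that:*

1. *$F(u)$ vanishes to infinite order on $K$, and $j^su$ is $1/s$-close to the $s$-jet part of $\tau$;*
2. *$u=u^0$ on the part of its domain in $W(2\eta)$, and for $z\in Z_0$;*
3. *every compact subset of $A\setminus K$ has width $<1/s$;*
4. *$K\setminus W(\eta)$ contains no regular arc.*

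**Proof.** Fix $L$ large compared with $s,r,q$. Apply Lemma 7 with $a=q$ and an order much larger than $L^3$. Let $u_0$ be the resulting map, $\delta_0=\delta/11$, and $H_0$ the open $\delta_0$-neighbourhood of $H$.

We run the iteration on sets $K_j=A(10\delta_j)\setminus H_j$. The initial triple is an $L$-approximation. We construct a corrector for one step, omitting the index $j$.

Put
$$\kappa=\frac1{10q},\qquad\alpha_a=\delta^{1+(2a-1)\kappa},\qquad\beta_a=\delta^{1+2a\kappa},$$
so that $\delta\gg\alpha_1\gg\beta_1\gg\dots\gg\alpha_q\gg\beta_q\gg\delta^{5/4}$. Write $g=\sum g_{a\mu}$, where $g_{a\mu}=\theta_a\,\rho_\mu(x'/\alpha_a)\,g$ in the chart with $x_1=f_a$. Define
$$\phi_{a\mu}=G_{c,N}\,g_{a\mu}\quad\text{on the layer }c<x_1<c+\beta_a,\qquad c\in\beta_a\big(\mathbb Z+\tfrac\mu m\big),$$
with $N=r+20qL$. This function jumps only on $\Sigma_a[\alpha_a,\beta_a]$, and it is supported within distance $O(\beta_a)$ of $\operatorname{supp}g$.

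Rescale the coordinates by $\alpha_a$. The coefficients of $\alpha_a^d\Delta_u$ then have bounded derivatives up to order $L^3$, and the layers have thickness $\delta^\kappa$. Only $O(qL)$ derivatives of $g$ are needed, so (2) and (5) give, off the screen,
$$|j^t\phi_{a\mu}|\le C\delta^{L-1-r}\alpha_a^{-t}\qquad(t\le10L),$$
$$|j^r(\Delta_u\phi_{a\mu}-g_{a\mu})|\le C\delta^{L-1-r}\alpha_a^{-r}\delta^{\kappa(N-r)}\le C\delta^{2L}.$$
Let $D$ be the open $\delta^{5/4}$-neighbourhood of the $q$ screens. Multiply $\sum\phi_{a\mu}$ by a cut-off at scale $\delta^{5/4}$ which vanishes near the screens and equals 1 near $M\setminus D$. With $H^+=\operatorname{int}H(4\delta)\cup D$, this is a corrector.

By (S1), Lemma 4 and descending induction on $a$, the $2\delta^{5/4}$-neighbourhood of the screens with indices $\ge a$ has width $O(\alpha_a)$. So $\operatorname{wd}D(10\delta^+)<\delta$, and Lemma 4 gives
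$$\operatorname{wd}H^+(10\delta^+)\le\operatorname{wd}H(10\delta)+2\delta. \tag{9}$$
At each step the supports of the error and of the corrections spread by $O(\delta)$, as do the old holes. Thus these supports stay away from $W(2\eta)$, and the holes stay away from $W$. For $z\in Z_0$ all corrections vanish.

Lemma 6 gives items 1 and 2, with $K=A\setminus\bigcup H_j$. A compact subset of $A\setminus K$ lies in one $H_j$, so (9) gives item 3. Finally, a regular arc in $A\setminus W(\eta)$ passes through a point of some $\operatorname{int}P_a$ at which $df_a\ne0$ on the arc. By (S2) it meets $H_j$ for large $j$. $\square$

The non-singularity of the characteristics enters only now. Let $P$ be a linear system with real scalar principal symbol. Call a compact set $K$ *admissible* for $P$ if no complete null bicharacteristic lies over $K$, and $P^*\psi=0$ has no non-zero smooth solution supported in $K$. Bicharacteristics are taken on the cosphere bundle. The following statement is proved in the Appendix.

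**Proposition 9.** *Let $K$ be admissible for $P$. There are a compact neighbourhood $K'$ of $K$, an integer $r_0$, and a $C^{r_0}$-neighbourhood $\mathcal V$ of $P$ among systems with real scalar principal symbol, such that for every $P'\in\mathcal V$:*

1. *$K'$ is admissible for $P'$.*
2. *For every smooth $g$, the equation $P'\phi=g$ has a smooth solution on $K'$ with the following estimate. Suppose $\delta\le1$ and, for $t\le N+n$, the coefficients of $P'$ have $C^{t+1}$ norms $O(\delta^{-t})$ and $\|g\|_t\le\delta^{-t}$. Then $\|\phi\|_t\le C_N\delta^{-t-n}$ for $t\le N$, uniformly in $P'$.*

Suppose that $W$ is admissible for $\Delta_{u^0}$, for all $z$. By Proposition 9 we may take $\eta$ so small that $W(\eta)$ is admissible too. Let $K,u$ be given by Proposition 8.

We claim that $K$ is admissible for $\Delta_u$. Since $d_\xi p\ne0$, bicharacteristics project to regular curves. So a bicharacteristic lying over $K$ lies over $W(\eta)$. Also $K\setminus W(\eta)$ has empty interior, so a smooth section supported in $K$ is supported in $W(\eta)$. As $u=u^0$ near $K\cap W(\eta)$, the claim follows.

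Run the iteration again, with $u_0=u$, a new small $\delta_0$, and $K_j=K(\delta_0+10\delta_j)$. Since $F(u)$ is flat on $K$, the initial triple is an $L$-approximation for any prescribed $L$, once $\delta_0$ is small. Take $L$ so large that, by (7), the operators $\Delta_{u_j}$ stay in the neighbourhoods given by Proposition 9. Finitely many of these suffice for all $z$.

The coefficient bounds required there follow from (7). Proposition 9 and (5), followed by a cut-off at scale $\delta_j$, give a corrector for each $z$. This corrector also satisfies (6) for nearby $z$. The conditions (6) are convex in $\phi$, so a partition of unity on $Z$ gives a continuous family of correctors. We choose it to vanish on $Z_0$, where $g=0$.

Lemma 6 now yields an exact solution $\tilde u$ on $K(\delta_0)$, as close to $u$ in $C^s$ as we wish. Put $W'=K(\delta_0/2)$. By Proposition 9 it is admissible for $\Delta_{\tilde u}$. Moreover,
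$$W\subset\operatorname{int}W',\qquad\operatorname{wd}(A\setminus\operatorname{int}W')<1/s .$$
Interpolate between $\tau$ and $j^\infty\tilde u$ by (1), taking for $t$ a cut-off equal to 1 near $W'$. We obtain a formal solution $\tau'$ which is holonomic near $W'$. It equals $\tau$ outside a compact set and for $z\in Z_0$, and it is arbitrarily close to $\tau$ when $s$ is large.

To finish, decrease $\varepsilon$ so that the closed $\varepsilon$-neighbourhood of $\tau$ in $\mathcal E_\infty$, for a complete metric, lies in $\mathcal R_\infty$. Start with $W_0=\emptyset$, $\tau_0=\tau$, and repeat the construction with sets $A_i$ exhausting $M$. We get $W_i,\tau_i$ with
$$\operatorname{dist}(\tau_i,\tau_{i-1})<2^{-i}\varepsilon,\qquad\operatorname{wd}(A_i\setminus\operatorname{int}W_i)<1/i .$$
The $\tau_i$ converge to a continuous section $\tilde\tau$ of $\mathcal R_\infty$. On $\operatorname{int}W_i$ all later terms are holonomic and their jets converge, so $\tilde\tau$ is holonomic there. The set $\Xi=M\setminus\bigcup\operatorname{int}W_i$ is tame. $\square$

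## 6. Proof of Theorem 2

The space of formal solutions is weakly equivalent to the space of continuous sections of $\mathcal R$. This follows by smoothing, since $\mathcal R_\infty\to\mathcal R$ is a tower of affine bundles. So consider a family $\tau_z$, $z\in D^i$, which is holonomic for $z\in\partial D^i$. We must deform it, through such families, to a holonomic one.

Take $\Xi$ and $u_z$ from Theorem 1, with $\varepsilon$ so small that (1) joins $\tau_z$ to $j^\infty u_z$ within $\mathcal R_\infty$ over $M\setminus\Xi$. This homotopy is constant for $z\in\partial D^i$.

An open manifold contains a polyhedron of positive codimension, into any neighbourhood of which it can be compressed by an isotopy ([EM], 4.3.1). By Lemma 5, there is therefore an isotopy of embeddings $e_t:M\to M$ with $e_0=\mathrm{id}$ and $e_1(M)\cap\Xi=\emptyset$. The required deformation is $e_t^*\tau_z$, followed by the pull-back of (1) under $e_1$. $\square$

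## 7. Proof of the Corollary

**1.** The equation $\operatorname{Ric}(g)=\lambda g$ is formally integrable in every signature ([Ga], [K]). Each $\mathcal E_l$ is a tower of affine bundles over the bundle of metrics. Put $Bh=\operatorname{div}h-\frac12d\operatorname{tr}h$. Then $B\ell=0$, and
$$-2\sigma_\xi(\ell)h+\xi\otimes\sigma_\xi(B)h+\sigma_\xi(B)h\otimes\xi=g^{-1}(\xi,\xi)\,h .$$
This is (P1). The operator $B$ is the divergence composed with the invertible map $h\mapsto h-\frac12(\operatorname{tr}h)g$. So its symbol is onto for all complex $\xi\ne0$.

Let $\mathcal R\subset\mathcal E_{s+3}$ be the open invariant set where the linear equations
$$\nabla_X\nabla^j\mathrm{Rm}+A\cdot\nabla^j\mathrm{Rm}=0,\qquad0\le j\le s, \tag{10}$$
have no non-zero solution $(X,A)\in T\oplus\mathfrak{so}(T,g)$.

Let $X$ be a vector field and $A$ the skew part of $\nabla X$, acting as in the Lie derivative. The left side of (10) is then $L_X\nabla^j\mathrm{Rm}$, up to a term linear in $L_Xg$. By naturality it is a total differential operator applied to $L_Xg$. So on $\mathcal R$ the operator $X\mapsto L_Xg$ has a differential left inverse. Taking adjoints gives a right inverse of the divergence, and hence (P2).

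It remains to see that $\mathcal R$ is large. Fix a point, the value of $g$ there, and $(X,A)\ne0$. Since $n\ge4$, every complex null covector $\zeta\neq0$ lies in a totally isotropic plane $\langle\zeta,\omega\rangle$. The tensor $\zeta^{i+2}\otimes\omega^2$ belongs to the complexified symbol of $\mathcal E_{i+2}$. It changes $\nabla^i\mathrm{Rm}$ by a non-zero multiple of $\zeta^{\otimes i}\otimes(\zeta\wedge\omega)^{\otimes2}$.

- If $X\ne0$, choose $\zeta$ with $\zeta(X)\ne0$. The $j$-th equation (10) is then a non-constant affine condition on every fibre of $\mathcal E_{j+3}\to\mathcal E_{j+2}$.
- If $X=0$, choose $\zeta$ not an eigenvector of $A$. This is possible because the complex null cone is irreducible and spans the space. For $j\ge1$, the $j$-th equation is then a non-constant affine condition on every fibre of $\mathcal E_{j+2}\to\mathcal E_{j+1}$.

In both cases (10) has codimension at least $s$. So the complement of $\mathcal R$ is fibrewise semialgebraic, of codimension at least $s-n(n+1)/2$. For large $s$, general position lifts any metric to a section of $\mathcal R$, up to a small homotopy. Theorem 2 applies.

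The last assertion follows because a metric of signature $(n-i,i)$ exists iff $TM$ has a subbundle of rank $i$.

**2.** The mean curvature takes values in the normal bundle, and its symbol is $v\mapsto g^{-1}(\xi,\xi)v^\perp$, where $g$ is the induced metric. So the equation is formally integrable and of principal type, with $E'=0$. It is an affine bundle over the open set of non-degenerate 1-jets. By Theorem 2 and Gromov's theorem, both spaces of immersions are weakly equivalent to the space of sections of this open set.

**3.** The orientations determine a unit normal $\mathbf n$. On the equation the symbol is $v\mapsto-\mathrm{II}^{-1}(\xi,\xi)\langle v,\mathbf n\rangle$, so again we have principal type with $E'=0$. Rescaling $\mathrm{II}$ deformation retracts the relation $\det\mathrm{II}<0$ onto the equation, and we conclude as in part 2.

Over a given immersion, the indefinite forms make a bundle with connected fibre. It has a section, because $M$ has the homotopy type of a graph. $\square$

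## 8. Examples

**Example 1.** Lewy's equation [Le] is a determined real $2\times2$ system on $\mathbb R^3$. It has formal solutions, but no smooth solution on any open set. It satisfies Definition 1 with $p=\det\sigma(\ell)$, except that $d_\xi p$ vanishes at the real zeros of $p$. So the condition on characteristics cannot be dropped.

**Example 2.** For $n=3$, the equation $\operatorname{Ric}(g)=0$ satisfies all conditions except the existence of $R$. Consider Riemannian metrics on $M=S^2\times\mathbb R$. The formal solutions form a contractible space. Genuine solutions are flat, so they are immersions $M\to\mathbb R^3$ modulo Euclidean motions.

If this space were weakly contractible, the space of immersions would be weakly equivalent to $O(3)$. By the Smale–Hirsch theorem it is equivalent to $\operatorname{Map}(S^2,O(3))$, whose components have fundamental group $\mathbb Z_2\oplus\mathbb Z$. Thus Theorem 2 fails without $R$.

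**Example 3.** The Cauchy–Riemann system on $\mathbb C^2$ is involutive and elliptic, but violates (P2). By Hartogs' theorem, a holomorphic function outside a tame set extends over the balls covering that set. By Liouville's theorem it cannot uniformly approximate a non-constant bounded function. So involutivity alone does not imply Theorem 1.

**Example 4.** Theorem 1 applies to $u_{xy}=0$ and gives smooth solutions on $\mathbb R^2\setminus\Xi$ with $u_x$ close to $y$. For an analytic solution on this connected set, $u_x$ depends only on $x$, by analytic continuation. Hence the theorem has no real analytic version, even for analytic equations.

## 9. Further remarks

Proposition 8 uses only that $p$ is a non-zero polynomial at each point. It therefore holds for every smooth determined system with $\det\sigma(\ell)\not\equiv0$ at each point, including Lewy's. The type of the system matters only in the passage from flat errors to zero errors, and only through the linear Proposition 9.

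Condition (P1) allows a hypersurface of characteristics, while (P2) requires the Bianchi operator to have none. Systems with characteristic variety of higher codimension lie outside this class, and Example 3 shows that they need larger exceptional sets. We do not know the correct form of Theorem 1 for them.

## Appendix. Linear systems of principal type

We prove Proposition 9. It is a stable, quantitative form of the semi-global solvability theorem of [DH]. We use complex absorption, as in [V], together with the pseudodifferential calculus and Gårding's inequality ([H], Ch. XVIII). Here $|\cdot|_t$ is the Sobolev norm.

Complexify, and normalize $P$ so that its principal symbol in the variables $-i\partial$ is the real scalar $p$, of degree $d$. Place a neighbourhood of $K$ in a closed manifold $X$, and extend all operators using a fixed real cut-off.

There is a function $a$, homogeneous of degree 0, with $H_pa>0$ on the characteristic set over $K$. Otherwise the Hahn–Banach theorem gives, as in [Su], an invariant probability measure on this set in the cosphere bundle. Its support would contain a complete bicharacteristic.

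Choose a smooth $\omega\ge0$ which vanishes near $K$ and is positive outside a slightly larger neighbourhood. Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$, and put
$$\mathcal P=P'+i\,\omega\Lambda^d\omega .$$
If the neighbourhoods are small and $P'$ is close to $P$, then its symbol $p'$ satisfies, for some $c,C_0>0$,
$$H_{p'}a+C_0|\xi|^{-d-1}|\sigma(\mathcal P)|^2\ge2c|\xi|^{d-1}. \tag{11}$$

**The basic estimate.** For every matrix pseudodifferential operator $\mathcal B$ of order $d-1$,
$$|\phi|_{d-1}\le C\big(|(\mathcal P+\mathcal B)\phi|_0+|\phi|_{d-2}\big). \tag{12}$$

To prove it, put $e=(d-1)/2$ and $\psi=\mathcal A\phi$, where $\mathcal A$ is scalar with principal symbol $|\xi|^e\exp(\lambda a)$. Modulo operators of order $e+d-2$,
$$\mathcal A(\mathcal P+\mathcal B)=(\mathcal P+\mathcal B+\mathcal B_\lambda)\mathcal A,$$
where $\mathcal B_\lambda$ is scalar of order $d-1$ and $\operatorname{Im}\sigma(\mathcal B_\lambda)=\lambda H_{p'}a+eH_{p'}\log|\xi|$. Since $\omega\Lambda^d\omega\ge0$, Gårding's inequality for (11) gives
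$$\operatorname{Im}\big((\mathcal P+\mathcal B+\mathcal B_\lambda)\psi,\psi\big)\ge(c\lambda-C_1)|\psi|_e^2-C_\lambda\big(|\mathcal P\psi|_{-e-1}^2+|\psi|_{e-1/2}^2\big),$$
with $C_1$ independent of $\lambda$.

Both $|(\mathcal P+\mathcal B+\mathcal B_\lambda)\psi|_{-e}$ and $|\mathcal P\psi|_{-e-1}$ are bounded by the right side of (12). Take $c\lambda>C_1+1$. Interpolation and the ellipticity of $\mathcal A$ then give (12).

The constant in (12) depends on finitely many symbol seminorms of $\mathcal P$ and $\mathcal B$. The number of derivatives involved depends only on $n$ and $d$, and this fixes $r_0$. The same argument, with $-a$, applies to $-\mathcal P^*$.

Conjugation by $\Lambda^t(1+\epsilon\Lambda)^{-N}$ changes $\mathcal P$ by a family of order $d-1$, bounded in $\epsilon$. So (12) holds at every Sobolev level. Letting $\epsilon\to0$ and raising $t$ step by step, we see that a distribution $\phi$ is smooth whenever $\mathcal P\phi$ or $\mathcal P^*\phi$ is smooth.

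**Solvability.** For $P'=P$, the kernel of $\mathcal P^*$ is therefore finite-dimensional and consists of smooth sections. By admissibility, no non-zero element of it is supported in $K$. Choose smooth sections $e_1,\dots,e_\mu$, supported off $K$, whose scalar products separate this kernel. Let $K'$ be a compact neighbourhood of $K$ near which $\omega$ and the $e_i$ vanish and the cut-off equals 1.

For $\mathcal V$ small enough, we have uniformly in $P'\in\mathcal V$
$$|\psi|_0\le C\Big(|\mathcal P^*\psi|_{1-d}+\sum|(\psi,e_i)|\Big). \tag{13}$$
Otherwise there are $P'_j\to P$ and $\psi_j$ with $|\psi_j|_0=1$ for which the expression in brackets tends to zero. A subsequence converges in $H^{-1}$ to an element of the kernel orthogonal to all $e_i$, that is, to zero. This contradicts the estimate $|\psi|_0\le C(|\mathcal P^*\psi|_{1-d}+|\psi|_{-1})$.

Inequalities (11) and (13) show that $K'$ is admissible for $P'$. By duality, (13) also gives
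$$g=\mathcal P\phi+\sum c_ie_i,\qquad|\phi|_{d-1}+\sum|c_i|\le C|g|_0 .$$
Here $\phi$ is smooth, and $P'\phi=g$ on $K'$. For a real system with real data, take the real part.

**Higher derivatives.** Let the vector fields $X_j$ span $TX$, and apply (12) to the column $(X^I\phi)_{|I|\le t}$. In commuting $X^I$ with $\mathcal P$, the single commutators form an operator $\mathcal B$ of order $d-1$ on this column, uniformly bounded for $P'\in\mathcal V$. A $j$-fold commutator with $j\ge2$ has order $d$ and involves at most $j$ derivatives of the coefficients. Hence, for $1\le t\le N+n$,
$$|\phi|_{t+d-1}\le C\Big(\delta^{-t}+|\phi|_{t+d-2}+\sum_{j=2}^t\delta^{1-j}|\phi|_{t-j+d}\Big).$$
Induction gives $|\phi|_{t+d-1}\le C\delta^{-t}$, and the Sobolev embedding completes the proof. $\square$
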